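# Exceptional zeros of rational elliptic curves over arbitrary number fields, via the infinitesimal Jacquet–Rallis formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an elliptic curve over $\mathbb Q$, let $K$ be any number field and let $p\ge5$. We prove that the cyclotomic automorphic $\mathcal L$-invariant of $E/K$ at a prime of split multiplicative reduction above $p$ equals the $\mathcal L$-invariant of the Tate period. This gives the exceptional zero conjecture for $E/K$. For $K$ Galois over $\mathbb Q$, it also shows that the automorphic period and the Tate period are commensurable. We make no assumption on the signature of $K$, on its Galois group, or on the non-vanishing of $L$-values. The proof carries the Hida family of $E$ over to $K$ by means of an infinitesimal Jacquet–Rallis formula, in which the character of the determinant is replaced by the Satake parameters of a cusp form.

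**Résumé.** Soient $E$ une courbe elliptique sur $\mathbb Q$, $K$ un corps de nombres quelconque et $p\ge5$. Nous démontrons l'égalité des invariants $\mathcal L$ cyclotomiques automorphe et arithmétique de $E/K$, d'où la conjecture du zéro exceptionnel pour $E/K$.

**Contents.** 0. Introduction. 1. Prolegomena. 2. The infinitesimal formula for a cusp form. 3. Archimedean zeta integrals. 4. Base change. 5. $\mathcal L$-invariants.

## 0. Introduction

### 0.1. Context

In [Zy], Zydor establishes the infinitesimal form of the trace formula of Jacquet and Rallis [JR]. It is a sum of $\mathrm{GL}_n$-orbital integrals, twisted by $\eta(\det)|\det|^s$, and it is unchanged by partial Fourier transforms. The exponent $s$ is there because of its expected link with derivatives of $L$-functions. In this article we let $s$ vary with the place, and we apply the resulting formula to derivatives of $p$-adic $L$-functions.

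Let $E$ be an elliptic curve over a number field $K$. Suppose that it has split multiplicative reduction at $\mathfrak p\mid p$, with Tate period $q_E$, and put
$$\mathcal L_{\mathfrak p}(E)=\frac{\log_pN_{K_{\mathfrak p}/\mathbb Q_p}(q_E)}{\operatorname{ord}_{\mathfrak p}(q_E)}.$$
The exceptional zero conjecture, stated over $\mathbb Q$ in [MTT], makes two predictions. Each such prime produces a zero of the $p$-adic $L$-function, and the first Taylor coefficient not forced to vanish involves the product of the $\mathcal L_{\mathfrak p}(E)$. Greenberg and Stevens [GS] proved it over $\mathbb Q$. For totally real fields see Mok [Mo], Spieß [Sp] and Gehrmann–Rosso [GR].

For general $K$ and modular $E$, Deppe [De] constructed the $p$-adic $L$-function and proved the lower bound for its order of vanishing. Bergunde [Be] proved the formula with $q_E$ replaced by an automorphic period, defined through the cohomology of $\mathfrak p$-arithmetic groups. It remains to compare the two periods. Their commensurability is the $p$-adic uniformization conjecture, on which the construction of Darmon points rests [Da, Gr, GMS].

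When $K$ has a complex place there is no Shimura variety, and one does not know in general how to construct families of classical forms. Barrera Salazar and Williams [BW] treat base change to imaginary quadratic fields. Gehrmann [Ge] studies abelian base change under non-vanishing hypotheses. A similar difficulty for $\mathrm{GL}_n$ is approached in [BGW] through the non-abelian Leopoldt conjecture.

### 0.2. Our results

Let $E$ be an elliptic curve over $\mathbb Q$, let $K$ be an arbitrary number field and let $p\ge5$. Suppose that $E/K$ has split multiplicative reduction at $\mathfrak p\mid p$. Theorem 0.3 below attaches to $E/K$ a cuspidal representation $\Pi$ of $\mathrm{PGL}_2(\mathbb A_K)$. Let $D$ be a quaternion algebra over $K$, possibly $M_2(K)$, which is split above $p$ and to which $\Pi$ transfers. Let $\epsilon$ be a sign character at infinity. We write $q_\Pi\in K_{\mathfrak p}^*$ for the automorphic period attached to these data (see §5.1).

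**Theorem 0.1** (cf. Theorem 5.2 and Corollary 5.3). *We have*
$$\frac{\log_pN_{K_{\mathfrak p}/\mathbb Q_p}(q_\Pi)}{\operatorname{ord}_{\mathfrak p}(q_\Pi)}=\mathcal L_{\mathfrak p}(E).$$
*The lattices $q_\Pi^{\mathbb Z}$ and $q_E^{\mathbb Z}$ are commensurable if $K_{\mathfrak p}=\mathbb Q_p$. They are also commensurable if $K/\mathbb Q$ is Galois, $D$ is split and $\epsilon=1$.*

**Theorem 0.2** (cf. Theorem 5.4). *Suppose that $E/K$ has multiplicative reduction at all primes above $p$, split at $e$ of them and non-split at $e'$ of them. Then the cyclotomic $p$-adic $L$-function of $E/K$ vanishes to order at least $e$ at the central point $s=0$, and*
$$\frac1{e!}L_p^{(e)}(E/K,0)=2^{e'}\prod_{\mathfrak p\ \mathrm{split}}\mathcal L_{\mathfrak p}(E)\cdot\frac{L(E/K,1)}{\Omega_\Pi},$$
*where $\Omega_\Pi$ is the period that normalizes $L_p$. The order is exactly $e$ if and only if $L(E/K,1)\ne0$.*

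The proof deforms $\Pi$ in parallel weight. For this we must lift the members of the Hida family of $E$ to $K$, with control of their conductors. Dieulefait [Di] constructed such lifts for totally real $K$. We know of no published proof for general $K$, so Sections 1–4 give one.

**Theorem 0.3** (cf. Theorem 4.4). *Let $\pi$ be attached to a non-CM newform of weight $k\ge2$ and trivial character. There is a cuspidal representation $\Pi$ of $\mathrm{PGL}_2(\mathbb A_K)$ such that, at each place, either $\Pi_w$ is the local base change of $\pi$, or both are supercuspidal of the same conductor.*

This is where the Jacquet–Rallis space enters. Its invariants are pairs of polynomials $(f,g)$. As a function of $g$, an orbital integral is a Whittaker function over $\mathbb Q[T]/(f)$. As a function of $f$, it is one over $\mathbb Q[T]/(g)$. Base change in degrees less than $n$ therefore yields one of Zydor's Fourier symmetries in rank $n$ (Theorem 2.2), while base change in degree $n$ yields the other. The two commute, and the first does not preserve the number of real roots of $f$. This lets us add complex places one at a time.

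The induction on the rank by partial Fourier transforms comes from W. Zhang [Zh1] and Beuzart-Plessis [BP]. The use of a Weil representation to pass from some terms of a trace formula to others is inspired by [Zh2]. The removal of poles in §4.2 is in the spirit of Booker [Bo]. In Section 5 we adapt the big principal series of Gehrmann and Rosso [GR] to a family in which all primes above $p$ move together.

Three cases remain open here: curves not defined over $\mathbb Q$, the primes $2$ and $3$, and the full commensurability statement for general $K$ with $K_{\mathfrak p}\ne\mathbb Q_p$. In the last case we determine only the norm of $q_\Pi$.

## 1. Prolegomena

### 1.1. Kirillov models

Until the end of Section 4, $\pi$ is as in Theorem 0.3. It is tempered, by Deligne's theorem. Fix a finite set $S$ of primes containing $2$ and the primes where $\pi$ ramifies. A rational number is called *small* if it is close to $0$ in $\mathbb Q_S$. Let $\psi$ be the standard character of $\mathbb A/\mathbb Q$. Put
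$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad \bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad a(x)=\begin{pmatrix}x&0\\0&1\end{pmatrix},\quad w_0=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
For $y\ne0$ we have
$$\bar n(y)=n(1/y)\operatorname{diag}(1/y,y)\,w_0\,n(1/y).\tag{1.1}$$

For an étale $\mathbb Q_v$-algebra $K$, let $\pi_K$ be the local base change of $\pi_v$. We realize it in its smooth Kirillov model for $\psi\circ\operatorname{tr}$. Thus $n(x)W(\alpha)=\psi(\operatorname{tr}x\alpha)W(\alpha)$ and $a(x)W(\alpha)=W(x\alpha)$. We use the theory [JL] of the integrals
$$Z(W,\chi,s)=\int_{K^*}W(\alpha)\chi(\alpha)|N\alpha|^{s-1/2}\,d^*\alpha .$$

For an étale $\mathbb Q$-algebra $K$, let $\pi_K=\pi_{K,S}\otimes\pi_K^S$ be the restricted tensor product of these models. Put
$$\Theta(\mathbf W)=\sum_{\alpha\in K^*}\mathbf W(\alpha),\qquad \mathbf W\in\pi_K.$$
This continuous functional is invariant under the upper triangular matrices of $\mathrm{GL}_2(K)$. It is invariant under all of $\mathrm{GL}_2(K)$ if $\pi_K$ is cuspidal automorphic.

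Dieulefait [Di, Theorem 1.2] proved that every newform of weight $k\geq 2$ lifts to a Hilbert newform over every totally real field. By local–global compatibility for Hilbert modular forms, $\pi_K$ is therefore cuspidal automorphic when $K$ is totally real.

### 1.2. Weil representations

Let $(X,Q)$ be a quadratic space over $\mathbb Q_v$, with Fourier transform $\mathcal F$. In the Weil representation on $\mathcal S(X)$, the element $n(t)$ acts by $\psi(tQ)$, and $\bar n(t)$ acts by $\mathcal F^{-1}\psi(-tQ)\mathcal F$. These formulas are compatible with orthogonal sums, and no metaplectic cocycle enters them.

For $v\notin S$ we define a quadratic algebra $C_v$ and a unitary character $\omega$ of $C_v^*$:

- if $v$ is finite and $\pi_v=\mu_v\boxplus\mu_v^{-1}$, take $C_v=\mathbb Q_v^2$ and $\omega=(\mu_v,\mu_v^{-1})$;
- if $v=\infty$, take $C_v=\mathbb C$ and $\omega(z)=(z/|z|)^{k-1}$.

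Let $K$ be étale over $\mathbb Q_v$, let $L=K\otimes C_v$ and let $\beta\in K^*$. The construction of [JL, §§1–6] sends $\Phi\in\mathcal S(L)$ to the function
$$\alpha=\beta x\bar x\longmapsto|N\alpha|^{1/2}\int_{z\bar z=1}\Phi(xz)\,\omega(N_{L/C_v}(xz))\,dz,\tag{1.2}$$
extended by zero to $K^*$. This is a continuous $\mathrm{SL}_2(K)$-map from the Weil representation of $(L,\beta x\bar x)$ to $\pi_K$. It is onto when $v$ is finite.

### 1.3. The invariants

Let $V$ be a hermitian space of rank $n$ over $C_v$. Let $\mathfrak h$ be its space of self-adjoint operators. We give $\mathfrak h$ the quadratic form $\frac12\operatorname{tr}B^2$, and $V$ the form $\langle u,u\rangle$. Write $\rho_1(t)$ and $\rho_2(t)$ for the actions of $\bar n(t)$ on the first and second variables of $\mathcal S(\mathfrak h\times V)$. They commute with each other and with $\mathrm U(V)$.

Let $\mathcal A_n$ be the affine space of pairs $(f,g)$, with $f$ monic of degree $n$ and $\deg g<n$. The invariants of $(B,u)$ are
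$$f=\det(T-B),\qquad g=f\cdot\langle(T-B)^{-1}u,u\rangle .$$
The function $R=\det(\langle B^{i+j}u,u\rangle)_{0\le i,j<n}$ is a polynomial on $\mathcal A_n$. A non-empty fibre over a point where $R\ne0$ is a single free $\mathrm U(V)$-orbit.

We use two systems of coordinates on $\mathcal A_n$.

*First coordinates.* Suppose that $f$ is separable. Let $K_f$ be the algebra defined by $f$, and let $\theta$ be the class of $T$. We replace $g$ by $\alpha=g(\theta)/f'(\theta)$. Then $\langle B^iu,u\rangle=\operatorname{tr}(\alpha\theta^i)$ and $R=\operatorname{disc}(f)N\alpha$.

*Second coordinates.* Suppose that the coefficient $c$ of $T^{n-1}$ in $g$ is non-zero; note that $c=\langle u,u\rangle$. Write
$$g=cf^\flat,\qquad f=(T-d)f^\flat-g^\flat .$$
This identifies $\{c\ne0\}$ with $\mathbb G_m\times\mathbb G_a\times\mathcal A_{n-1}$, by $\mathfrak o\mapsto(c,d,\mathfrak o^\flat)$. Give $V^\flat=u^\perp$ the form $c^{-1}\langle\ ,\ \rangle$. Write $Bu=du+u^\flat$, and let $B^\flat$ be the compression of $B$ to $V^\flat$. Then $(B^\flat,u^\flat)$ has invariants $\mathfrak o^\flat$, and
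$$\tfrac12\operatorname{tr}B^2=\tfrac12d^2+\tfrac12\operatorname{tr}(B^\flat)^2+\langle u^\flat,u^\flat\rangle_{V^\flat},\qquad R(\mathfrak o)=c^nR(\mathfrak o^\flat).\tag{1.3}$$

We define dense open sets $\mathcal A_n^\circ$ inductively. Put $\mathcal A_0^\circ=\mathcal A_0$. A point lies in $\mathcal A_n^\circ$ if $f$ is separable, $c\ne0$ and $\mathfrak o^\flat\in\mathcal A_{n-1}^\circ$.

### 1.4. Orbital integrals

Fix a basis of $\bigwedge^nV$ and put $\Delta(B,u)=u\wedge Bu\wedge\dots\wedge B^{n-1}u\in C_v$. For $x\in\mathfrak h\times V$ with invariants $\mathfrak o$ and $R(\mathfrak o)\ne0$, put
$$O(\mathfrak o,\phi)=|R(\mathfrak o)|^{1/2}\int_{\mathrm U(V)}\phi(hx)\,\omega(\Delta(hx))\,dh .$$
If the fibre over $\mathfrak o$ is empty, put $O(\mathfrak o,\phi)=0$.

At a finite place we have $\mathrm U(V)=\mathrm{GL}_n(\mathbb Q_v)$, and this is the orbital integral of [Zy] for the character $\mu_v^2\circ\det$. There we use the standard lattice, with characteristic function $\phi^0$, and we give $\mathrm{GL}_n(\mathbb Z_v)$ volume $1$.

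**Lemma 1.1.**

(i) *For separable $f$, the function $O_f(\phi):\alpha\mapsto O((f,\alpha),\phi)$ lies in $\pi_{K_f}$, and $O_f(\rho_2(t)\phi)=\bar n(t)O_f(\phi)$. At a finite place $O_f$ is onto. If $f$ is integral with unit discriminant, $O_f(\phi^0)$ is the normalized spherical vector.*

(ii) *For $c\ne0$ represented by $V$, there is a linear map $\phi\mapsto\phi^c\in\mathcal S(\mathbb Q_v\times\mathfrak h^\flat\times V^\flat)$ such that*
$$O(\mathfrak o,\phi)=O(\mathfrak o^\flat,\phi^c(d,\cdot)).$$
*It carries $\rho_1(t)$ to the product of $\bar n(t)$ acting on $d$ and of $\rho_1(t)\rho_2(t)$ acting on $(B^\flat,u^\flat)$. If $c$ is a unit, it carries $\phi^0$ to the characteristic function of the standard lattice.*

*Proof.* (i) There are finitely many conjugacy classes of operators $B_0$ with polynomial $f$. For each of them, $V$ is a hermitian line $(L,\beta x\bar x)$ over $L=K_f\otimes C_v$. The centralizer $\mathrm T$ of $B_0$ is the group $\{z\bar z=1\}$, and $\Delta(B_0,x)=N_{L/C_v}(x)\Delta(B_0,1)$. The class of $B_0$ therefore contributes a constant multiple of (1.2), applied to
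$$\Phi(x)=\int_{\mathrm U(V)/\mathrm T}\phi(hB_0h^{-1},hx)\,\omega(\det h)\,dh.\tag{1.4}$$
Here we choose the representatives $h$ measurably and of minimal norm.

At a finite place, (1.4) is an integral over a compact set. At infinity, for $B_0$ in a bounded part of a fixed Cartan subspace, we have
$$\|h\|\ll(1+|hB_0h^{-1}|)^A\,|\operatorname{disc}f|^{-A}\tag{1.5}$$
for some $A$. For one fixed $B_0$ this is the Łojasiewicz inequality, since the orbit is closed. The uniform version follows because the spectral projectors of $B_0$ are polynomials in $B_0$ with coefficients $O(|\operatorname{disc}f|^{-1})$. Hence (1.4) converges in $\mathcal S(V)$, and it depends continuously on the regular element $B_0$. The map $\phi\mapsto\Phi$ commutes with $\bar n(t)$.

At a finite place, a function $\phi$ concentrated near $B_0$ produces any prescribed $\Phi$. In the unramified case, the integral conjugates of $B_0$ form one $\mathrm{GL}_n(\mathbb Z_v)$-orbit, which gives the last assertion.

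(ii) Fix $u$ of norm $c$. Take $\phi^c(B)$ to be a suitable constant times
$$\int_{\mathrm U(V)/\mathrm U(V^\flat)}\phi(hBh^{-1},hu)\,\omega(\det h)\,dh,$$
with representatives chosen as before. The assertions follow from (1.3) and from $\Delta(B,u)=u\wedge\Delta(B^\flat,u^\flat)$. ∎

## 2. The infinitesimal formula for a cusp form

### 2.1. Convergence

Fix a hermitian space $V_\infty$ of rank $n$ and of any signature. Let $\phi$ lie in the restricted tensor product of the spaces $\mathcal S(\mathfrak h_v\times V_v)$ for $v\notin S$. Let $\xi\in C_c^\infty(\mathcal A_n^\circ(\mathbb Q_S))$. Put
$$I(\xi,\phi)=\sum_{\mathfrak o\in\mathcal A_n^\circ(\mathbb Q)}\xi(\mathfrak o)\,O(\mathfrak o,\phi).$$

**Lemma 2.1.** *This sum converges absolutely and is continuous in $\phi_\infty$.*

*Proof.* Only points $\mathfrak o$ in a lattice contribute. Thus $R(\mathfrak o)$ is a non-zero rational number with bounded denominator.

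An element $h$ is recovered from $x$ and $hx$ as the quotient of their matrices $(u,Bu,\dots,B^{n-1}u)$. At a finite place this gives
$$|O(\mathfrak o,\phi_v)|\le c_v\max(1,|R(\mathfrak o)|_v^{-A}),$$
with $A$ independent of $v$ and $c_v=1$ for almost all $v$. The product of these bounds grows polynomially with $\mathfrak o$.

At infinity, choose $x$ of minimal norm in its orbit. Both $\|h\|$ and $|\mathfrak o|$ are then bounded by a power of $1+|hx|$. So $O(\mathfrak o,\phi_\infty)$ decreases rapidly in $\mathfrak o$, with bounds given by Schwartz seminorms. ∎

By Lemma 1.1(i),
$$I(\xi,\phi)=\sum_f\Theta\big(\xi(f,\cdot)\otimes O_f(\phi)\big).\tag{2.1}$$

### 2.2. The formula

Let $f\in\mathbb Q[T]$ be monic and separable of degree $n$, and let $K=K_f$. Call $\xi\in C_c^\infty(K_S^*)$ *adapted to $f$* if $(f,\alpha)\in\mathcal A_n^\circ(\mathbb Q_S)$ for every $\alpha$ in its support. We say that $f$ has *property* (V) if
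$$\Theta(\xi\otimes\bar n(y)W)=\Theta(\xi\otimes W)\tag{2.2}$$
for all $W\in\pi_K^S$, all adapted $\xi$, and all $y\in\mathbb Q$ such that $\bar n(y)\xi=\xi$ in $\pi_{K,S}$. By §1.1, polynomials with only real roots have property (V).

If $f_1$ is close to $f$ in $\mathbb Q_S[T]$, it has a unique root in $K_S$ close to $\theta$. We use this root to identify $K_{f_1,S}$ with $K_S$.

**Theorem 2.2.** *Suppose that* (V) *holds in degrees less than $n$. Let $\xi\in C_c^\infty(\mathcal A_n^\circ(\mathbb Q_S))$. If $t\in\mathbb Q$ is small enough in terms of $\xi$, then*
$$I(\xi,\rho_1(t)\phi)=I(\xi,\phi)$$
*for all $V_\infty$ and all $\phi$.*

*Proof.* We use induction on $n$, the case $n=0$ being trivial. The function $\xi$ is a finite sum of products $\xi_1(c)\xi_2(d)\xi_3(\mathfrak o^\flat)$, with $\xi_3\in C_c^\infty(\mathcal A^\circ_{n-1}(\mathbb Q_S))$. By Lemma 1.1(ii), such a product contributes
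$$\sum_{c\in\mathbb Q^*}\xi_1(c)\sum_{d\in\mathbb Q}\xi_2(d)\,I(\xi_3,\phi^c(d,\cdot)),$$
where the $c$ not represented by $V_\infty$ are omitted. We check that each of the three operators in Lemma 1.1(ii) preserves the inner sum, under a condition on $t$ that does not depend on $c$.

- For the operator on $d$, this is Poisson summation, provided $\bar n(t)$ fixes $\xi_2$.
- For $\rho_1(t)$, it is the induction hypothesis.
- For $\rho_2(t)$, it follows from (2.1) and (V) in degree $n-1$, provided $\bar n(t)$ fixes every $\xi_3(f^\flat,\cdot)$.

By compactness and the identification above, the pairs $(K_{f^\flat,S},\xi_3(f^\flat,\cdot))$ with non-zero second entry fall into finitely many isomorphism classes. So the last condition holds for small $t$. ∎

When $\pi$ is replaced by an Eisenstein series, Theorem 2.2 and property (V) correspond to Zydor's invariance under Fourier transforms on $\mathfrak{gl}_n$ and on the vector and covector, respectively.

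### 2.3. Adding a complex place

The *type* of a real polynomial is its number of pairs of non-real roots. Let $r\ge1$, and let $V_\infty$ have signature $(n-r,r)$.

Let $\Omega\subset\mathfrak h_\infty$ be the set of operators that have a simple real eigenvalue with a negative eigenline. It is open and stable under $\mathbb R^*$. The orthogonal complement of such a line has signature $(n-r,r-1)$, so every element of $\Omega$ has type less than $r$. Let $\mathcal S_\Omega$ be the space of Schwartz functions whose Fourier transform in $B$ vanishes outside $\Omega\times V_\infty$.

**Proposition 2.3.** *Suppose that* (V) *holds in degrees less than $n$, and in degree $n$ for types less than $r$. Let $f_0$ have degree $n$ and type $r$. Then (2.2) holds for $f_0$ whenever $W=W_\infty\otimes W^\infty$ with $W_\infty\in O_{f_0}(\mathcal S_\Omega)$.*

*Proof.* Let $\xi_0$ be adapted to $f_0$ and fixed by $\bar n(y)$. For $f$ in a small compact open neighbourhood of $f_0$, put $\xi(f,\cdot)=\xi_0$. Put $\xi=0$ elsewhere. Consider
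$$J(\phi)=I(\xi,\rho_2(y)\phi)-I(\xi,\phi).$$
By (2.1) and the hypothesis on types less than $r$, we have $J(\phi)=0$ if $\phi_\infty$ vanishes outside $\Omega\times V_\infty$. By Theorem 2.2, we have $J\circ\rho_1(t)=J$ for some rational $t\ne0$.

Now let $\phi_\infty\in\mathcal S_\Omega$, and put $\phi'=\psi_\infty(-\operatorname{tr}B^2/2t)\,\phi$. By (1.1), the component of $\rho_1(t)\phi'$ at infinity vanishes outside $\Omega\times V_\infty$. Hence $J(\phi')=0$.

The finite components of $\phi$ are arbitrary. Multiply one of them by the characteristic function of a shrinking neighbourhood of $f_0$, viewed as a function of $B$. This commutes with $\rho_2(y)$. By dominated convergence, the term $f=f_0$ of $J(\phi')$ vanishes.

On that term, $\psi_\infty(-\operatorname{tr}B^2/2t)$ is a non-zero constant. Since $O_{f_0}$ is onto at the finite places, the result follows. ∎

## 3. Archimedean zeta integrals

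We now determine what the vectors in Proposition 2.3 can detect. Let $K_\infty=\mathbb C^r\times\mathbb R^{n-2r}$ with $r\geq1$. Take $V=K_\infty\otimes\mathbb C$ with the form $\operatorname{tr}(x\bar y)$, which has signature $(n-r,r)$. A generator $\theta$ of $K_\infty$, with polynomial $f$, identifies $K_f$ with $K_\infty$. We then write $O_\theta$ for $O_f$. An index $1$ refers to the first complex factor.

Let $\chi$ be a unitary character of $K_\infty^*$. Call $s_0$ *exceptional* for $\chi$ if
$$\chi_1(\alpha)|\alpha\bar\alpha|^{s_0-1/2}=(\alpha/|\alpha|)^j\quad\text{for an integer }j\text{ with }|j|\le k-2 .$$
There is at most one exceptional point, and it has real part $1/2$.

**Proposition 3.1.** *Let $0<\operatorname{Re}s_0<1$. There exist $\theta$ and $\phi\in\mathcal S_\Omega$ such that $Z(O_\theta(\phi),\chi,s)$ is non-zero at $s_0$ if $s_0$ is not exceptional, and vanishes there to order at most one if $s_0$ is exceptional.*

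*Proof.* Suppose that all these integrals vanish at $s_0$.

*Step 1: a distribution with restricted wave front set.* The signature of $V$ forces the real eigenlines of an operator of type $r$ to be positive. So every operator with the same polynomial as $\theta$ is conjugate to $\theta$. Unfolding (1.2) and (1.4) gives
$$Z(O_\theta(\phi),\chi,s)=C|\operatorname{disc}\theta|^{1/2}\int_{\mathrm U(V)/\mathrm T}\int_V\phi(B,u)\,\omega(\Delta)\,\chi(\alpha)|N\alpha|^{s-1}\,du\,dh .$$
Here $B=h\theta h^{-1}$, and $\Delta$ and $\alpha$ are evaluated at $(B,u)$. By (1.5), for bounded $\theta$ the integral of the absolute value is at most a Schwartz seminorm of $\phi$ times a power of $|\operatorname{disc}\theta|^{-1}$. This bound is locally uniform in $\operatorname{Re}s>0$.

Choose $B_*=(0,\theta')\in K_\infty$, where $\theta'$ has distinct non-zero eigenvalues. Let $H(\theta)$ be a smooth cut-off with small support, equal to $1$ near $B_*$. Put $\tau=\operatorname{Im}\theta_1$. When $B$ is conjugate to an element $\theta$ in the support of $H$ with $\tau>0$, define
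$$\nu(B,u)=H(\theta)\,\tau^z\,\omega(\Delta)\,\chi(\alpha)|N\alpha|^{s_0-1}.$$
Put $\nu=0$ otherwise.

On the support of $H$ we have $|\operatorname{disc}\theta|\asymp\tau^2$. For $\operatorname{Re}z$ large, the Weyl integration formula therefore shows that $\nu$ is a tempered, locally integrable function that annihilates $\mathcal S_\Omega$. Its full Fourier transform vanishes on $\Omega\times V$. By [Hö, Lemma 8.1.7], no covector in the wave front set of $\nu$ has its $\mathfrak h$-component in $\Omega$.

*Step 2: local coordinates.* Write $V=V_1\oplus V'$, where $V_1=\ker B_*$ has signature $(1,1)$. Choose $u_*$ with a negative component in $V_1$ and a $\theta'$-cyclic component in $V'$.

For $(B,u)$ near $(B_*,u_*)$, the two small eigenvalues of $B$ define a plane that depends smoothly on $B$. Let $u_1$ be the projection of $u$ to this plane, and let $c_1<0$ be its norm. Complete $u_1/\sqrt{-c_1}$ smoothly to an orthonormal basis of the plane. In this basis, the restriction of $B$ has matrix
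$$\begin{pmatrix}x+t&-\bar\zeta\\ \zeta&x-t\end{pmatrix},\qquad x,t\in\mathbb R,\ \zeta\in\mathbb C .$$

The map $(B,u)\mapsto(t,\zeta)$ is a submersion. Since $B_*$ vanishes on $V_1$, the differential $dt$ at the base point is the covector $(Y,0)$ with $Y=\operatorname{diag}(\frac12,-\frac12)\oplus0$. This $Y$ lies in $\Omega$.

The two small eigenvalues are non-real exactly when $|\zeta|>|t|$. In that case
$$\tau=\sqrt{|\zeta|^2-t^2},\qquad \alpha_1=\frac{c_1}{2\tau}(\tau-it).$$
The other components of $\alpha$ are smooth and non-zero, and $\Delta$ is $\zeta$ times a smooth non-zero function. Hence $\nu$ is a smooth non-zero function times
$$\nu_1(t,\zeta)=\mathbf 1_{|\zeta|>|t|}\;\tau^z\,(\zeta/|\zeta|)^{k-1}\,\chi'\big((\tau-it)/\tau\big),$$
where $\chi'(\alpha)=\chi_1(\alpha)|\alpha\bar\alpha|^{s_0-1}$.

By Step 1, the covectors $\pm dt$ do not lie in the wave front set of $\nu_1$ near the origin. Let $\kappa$ be a smooth cut-off with small support, equal to $1$ near $0$. Then the push-forward
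$$F(t)=\int_{\mathbb C}\nu_1(t,\zeta)\,\bar\zeta^{\,k-1}\,\kappa(|\zeta|^2-t^2)\,d\zeta$$
is smooth near $t=0$.

*Step 3: the singularity of $F$.* Write $\chi'(\alpha)|\alpha|^{k-1}=\alpha^a\bar\alpha^b$, so that $\operatorname{Re}(a+b)=2\operatorname{Re}s_0+k-3$. Put $z'=z+k+1-a-b$. Polar coordinates give
$$F(t)=2\pi\int_0^\infty\tau^{z'}G(\tau,t)\,\kappa(\tau^2)\,\frac{d\tau}\tau,\qquad G=(\tau-it)^a(\tau+it)^b .$$
The function $\partial_t^MG$ is homogeneous of degree $a+b-M$. If $0<\operatorname{Re}z'<M-\operatorname{Re}(a+b)$, we obtain, as $t\to0^+$,
$$F^{(M)}(t)=2\pi\,t^{z'+a+b-M}\int_0^\infty\tau^{z'}(\partial_t^MG)(\tau,1)\,\frac{d\tau}\tau+O(1).$$
The power of $t$ is unbounded. For $M$ large, the Mellin transform on the right must therefore vanish on an open strip. Hence $\partial_t^MG=0$.

So $G$ is a polynomial in $t$, which means that $a$ and $b$ are non-negative integers. Since $0<\operatorname{Re}s_0<1$, this forces $a+b=k-2$. Thus $s_0$ is exceptional, with $j=a-b$.

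Finally, suppose that all the integrals vanish to order at least two at an exceptional point. Then Step 1 also applies to $\nu\log|N\alpha|$. Near the base point, $\log|N\alpha|$ is $\log(1+t^2/\tau^2)$ plus a smooth function. Steps 2 and 3 therefore apply with $G\log(1+t^2/\tau^2)$ in place of $G$. This is not a polynomial in $t$, a contradiction. ∎

## 4. Base change

We prove the following statement by induction on the degree $n$, and for fixed $n$ on the type $r$.

**Proposition 4.1.** *Every monic separable $f\in\mathbb Q[T]$ has property* (V). *For each field factor $K$ of $K_f$, there is a cuspidal representation $\Pi$ of $\mathrm{PGL}_2(\mathbb A_K)$ with $\Pi^S\simeq\pi_K^S$.*

The case $r=0$ is Dieulefait's theorem. Let $r\ge1$, put $K=K_f$, and fix $\xi$ adapted to $f$.

The function $\xi$ remains adapted if the generator of $K$ is replaced by any $\theta\in K$ that is close to it at $S$. By weak approximation, these $\theta$ are dense in $K_\infty$. Let $\mathcal W$ be the span of the spaces $O_\theta(\mathcal S_\Omega)$ for these $\theta$. It has three properties:

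- it is stable under $n(\mathbb R)$;
- equation (2.2) holds for $W_\infty\in\mathcal W$, by Proposition 2.3;
- Proposition 3.1 holds with vectors in $\mathcal W$, by the continuity of (1.4).

In §§4.1–4.2 we assume that $K$ is a field. Choose its generator so that a non-zero adapted $\xi$ exists, and take $\xi$ supported in one coset of $\mathcal O_{K,S}^*=\prod_{v|S}\mathcal O_v^*$. Fix a complex place $w$, to serve as the first factor in Section 3.

### 4.1. Meromorphic continuation

For a unitary Hecke character $\chi$, let $\Lambda(s,\chi)$ be the complete Euler product of $\pi_K\otimes\chi$. It converges for $\operatorname{Re}s>1$.

We first note that at most four characters $\chi$ can have the property that $\Lambda(s,\chi)$ continues meromorphically with a pole at $s=1$. Indeed, suppose that $\chi_1,\dots,\chi_m$ are distinct and have it. Let $a_v$ be the normalized Hecke eigenvalues, so that $|a_v|\le2$. The Cauchy–Schwarz inequality and the orthogonality of Hecke characters give, as $\sigma\to1^+$,
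$$(m+o(1))\log\frac1{\sigma-1}\le\sum_v\frac{|a_v|\,|\sum_i\chi_i(v)|}{Nv^\sigma}\le(2\sqrt m+o(1))\log\frac1{\sigma-1}.$$

Let $y\in\mathbb Q^*$ be small, and put $\xi_y=n(1/y)\xi$. Call $\chi$ *visible* if $Z(\xi_y,\chi_S,s)$ is not identically zero. This integral is then a non-vanishing exponential in $s$. Visibility depends only on the restriction of $\chi$ to $\mathcal O_{K,S}^*$, and visible characters exist.

Their conductors at each place above $S$ tend to infinity as $y$ tends to $0$. For all small $y$, therefore, the following hold: $\bar n(y)\xi=\xi$; visible characters give trivial local $L$-factors at $S$; and no $\chi^{\pm1}|\cdot|^{it}$ with $\chi$ visible is one of the four characters above.

**Lemma 4.2.** *For visible $\chi$, the function $\Lambda(s,\chi)$ is meromorphic and satisfies the standard functional equation. Its only possible pole is a simple pole at the exceptional point. Away from that point, its finite part has polynomial growth in vertical strips.*

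*Proof.* Let $\mathbf W=\xi_y\otimes W$ with $W_\infty\in\mathcal W$. By (1.1) and (2.2), the identity
$$\Theta(w_0a(x)\mathbf W)=\Theta(a(x)\mathbf W)\tag{4.1}$$
holds for $x=1$. It then holds for every idele $x$ that is trivial at $S$ and at infinity, and for its multiples by $K^*$. These ideles are dense, by weak approximation. So (4.1) holds for all $x$.

It follows that $\Theta(a(x)\mathbf W)$ decreases rapidly as $|x|$ tends to $0$ or to infinity. Its Mellin transform is entire. It equals $Z(\mathbf W,\chi,s)$ for $\operatorname{Re}s>1$, and $Z(w_0\mathbf W,\chi^{-1},1-s)$ for $\operatorname{Re}s<0$.

Take test vectors at the finite places outside $S$. Proposition 3.1 and the local functional equations then give the continuation, the functional equation, and the assertion about poles in $0<\operatorname{Re}s<1$. There are no poles on the boundary of this strip, by the choice of $y$. There are none outside it, by the Euler product and the functional equation.

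For the growth, multiply the finite part by a linear factor to remove its possible pole. On any vertical strip, the resulting entire function is a quotient of bounded holomorphic functions, obtained from the global and the archimedean zeta integrals. Its logarithmic modulus therefore has a positive harmonic majorant. By Harnack's inequality, in a strip of width $A$ this majorant is $O(e^{\pi|\operatorname{Im}s|/A})$ on interior substrips. Take $A$ large. The Phragmén–Lindelöf principle then applies on any fixed substrip containing the critical strip. ∎

### 4.2. Removing the exceptional pole

**Lemma 4.3.** *For visible $\chi$, the function $\Lambda(s,\chi)$ is entire.*

*Proof.* For $y\in K^*$ with $\bar n(y)\xi=\xi$, define a functional on $\pi_K^S$ by
$$J_y(W)=\Theta(\xi\otimes\bar n(y)W)-\Theta(\xi\otimes W).$$
Let $\mathrm T_y\simeq\mathbb C^*$ be the torus $n(-1/y)\,a(K_w^*)\,n(1/y)$. It fixes the points $\infty$ and $-1/y$ of $\mathbb P^1(K_w)$.

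Suppose first that $y$ is rational and small. Let $W$ be arbitrary, and put $\mathbf W=\xi_y\otimes n(1/y)W$. Expand the difference of the two sides of (4.1) in characters of the norm-one idele class group. Invisible characters contribute nothing. By Mellin inversion and Lemma 4.2, a visible character contributes only the residue at its exceptional point.

Under $a(K_w^*)$, this residue transforms by one of the characters $(\alpha/|\alpha|)^j$ with $|j|\le k-2$. We conclude:
$$J_y\text{ is }\mathrm T_y\text{-finite and is invariant under }\mathbb R_{>0}\subset\mathrm T_y.\tag{4.2}$$
Let $\mathcal U\subset K_S^*$ be the open subgroup of those $x$ with $a(x)\xi=\xi$. For $x\in K^*\cap\mathcal U$ we have $J_{yx}=J_y\circ a(x)$. So (4.2) also holds for $yx$.

Fix a small rational $y$. Take a much smaller $b_0\in\mathbb Q^*$, and let $b\in K\cap b_0\mathcal U$. Then $n(b)\xi=\xi$ and $1+by\in\mathcal U$. Put $y'=y/(1+by)$. Comparing bottom rows of matrices gives $J_y\circ n(b)=J_{y'}$. Hence
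$$J_y-J_y\circ n(b)=J_{y-y'}\circ\bar n(y').\tag{4.3}$$
Since $y-y'\in b_0y^2\mathcal U$, assertion (4.2) applies to $y-y'$. So the right side of (4.3) is finite under the torus that fixes $-1/y$ and $-1/y'$.

Realize the unitary principal series $\pi_{K_w}$ on sections over $\mathbb P^1(\mathbb C)$. As a distribution in $W_w$, the right side of (4.3) is smooth away from these two points. In particular it is smooth near $\infty$.

For $t>0$, put $g_t=n(-1/y)\,a(1/t)\,n(1/y)\in\mathrm T_y$. As $t\to0$, the sections $g_tW_w$ remain bounded in $L^2$ and tend to $0$ in $C^\infty(\mathbb C)$. Thus the right side of (4.3), evaluated at $g_tW_w\otimes W^w$, tends to $0$. On the left side, use (4.2) and the relation $g_t^{-1}n(b)g_t=n(tb)$. The limit is
$$J_y(W_w\otimes W^w)-J_y(W_w\otimes n(b)W^w)=0 .$$

By strong approximation, the allowed $b$ are dense in the adeles away from $S$ and $w$. So $J_y$ is invariant under $n(K_v)$ for each finite place $v\nmid S$. It therefore vanishes whenever $W_v\in C_c^\infty(K_v^*)$.

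For such vectors, (4.1) holds with no restriction on $W_\infty$. We can choose them so that every local zeta integral is non-zero at the exceptional point. The local $L$-factors are finite there, so the residue of $\Lambda(s,\chi)$ vanishes. ∎

### 4.3. End of the induction

We use the following converse theorem [CPS, Theorem 2]. Consider an irreducible admissible generic representation of $\mathrm{GL}_2(\mathbb A_K)$, with automorphic central character and convergent Euler product. Suppose that its twists by all characters unramified at $S$ have entire $L$-functions, bounded in vertical strips and satisfying the standard functional equation. Then it agrees outside $S$ with an automorphic representation.

Apply this to $\pi_K\otimes\chi_0$, with $\chi_0$ visible, and twist back. We obtain an automorphic $\Pi$ with $\Pi^S\simeq\pi_K^S$.

If $\Pi$ were not cuspidal, it would come from two Hecke characters. The infinitesimal character shows that these are algebraic after a half-integral twist. The Galois representation of $\pi$ would then become reducible over $K$. This is impossible for a non-CM form [Ri].

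Now let $K=K_f$ be any étale algebra of degree $n$ and type $r$. Each of its field factors has a cuspidal lift, by what precedes or by induction. Let $\Pi$ be the product of these lifts. Let $\xi$ and $y$ be as in (V). In the Kirillov model of $\Pi_S$, put
$$\xi'=\Pi_S(\bar n(-y))\xi-\xi .$$
Since $\Pi$ is cuspidal automorphic, the difference of the two sides of (2.2) is $\Theta(\xi'\otimes W)$.

This difference vanishes when $W_\infty\in\mathcal W$. Shrinking the support of one finite component of $W$ isolates a single term. We find that $\xi'(\alpha)W_\infty(\alpha)=0$ for all $\alpha\in K^*$. Since $\mathcal W\ne0$, weak approximation gives $\xi'=0$. Thus (2.2) holds for every $W$, and Proposition 4.1 is proved. ∎

### 4.4. The places in $S$

**Theorem 4.4.** *Let $K$ be a number field, and let $\Pi$ be given by Proposition 4.1. At every place $w$, either $\Pi_w\simeq\pi_{K_w}$, or both representations are supercuspidal of the same conductor.*

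*Proof.* For a Hecke character $\chi$ of $K$ of finite order, put
$$\Gamma(K,\chi)=\prod_{w\mid S}\frac{\gamma(s,\Pi_w\otimes\chi_w)}{\gamma(s,\pi_{K_w}\otimes\chi_w)}.\tag{4.4}$$
We view this in the torsion-free group of non-zero meromorphic functions modulo constants.

The function $\Gamma(K,\chi)$ is the quotient of the two sides of the expected functional equation for $\pi_K\otimes\chi$. These two sides satisfy Artin formalism. By Brauer's theorem, $\Gamma$ extends to a homomorphism on virtual Artin characters of $\mathbb Q$, with $\Gamma(\operatorname{Ind}\chi)=\Gamma(K,\chi)$.

We claim that $\Gamma(\sigma)=1$ if $\sigma$ vanishes on all decomposition groups above $S$. By Artin's induction theorem, a positive multiple of $\sigma$ is an integral combination of characters $\operatorname{Ind}_H(\sigma|_H)$ with $H$ cyclic. Write $\sigma|_H=\sum m_\chi\chi$. At each place $w\mid S$ of the fixed field of $H$ we have $\sum m_\chi\chi_w=0$. The factors in (4.4) therefore cancel, which proves the claim.

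By weak approximation and the Grunwald–Wang theorem, there are a totally real field $K'$ and a character $\chi'$ of finite order with the same local data above $S$ as $(K,\chi)$. The claim and §1.1 give $\Gamma(K,\chi)=\Gamma(K',\chi')=1$.

Take $\chi$ arbitrary at one place $w\mid S$ and highly ramified at the others. By the stability of $\gamma$-factors, the ratio at $w$ in (4.4) is constant.

For a generic unitary representation, the zeros of the $\gamma$-factor in $\operatorname{Re}s<1/2$ determine the $L$-factor. So all twists of $\Pi_w$ and $\pi_{K_w}$ have the same $L$-factors, and hence the same conductors. The twisted $L$-factors detect supercuspidal representations and determine all the others. ∎

## 5. $\mathcal L$-invariants

### 5.1. Definitions

We return to the notation of §0.2. The curve $E$ has no complex multiplication, since its $j$-invariant is not integral. So Theorem 4.4 applies. It gives $L(s-\frac12,\Pi)=L(E/K,s)$, and $\Pi_{\mathfrak p}$ is the Steinberg representation.

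We follow [Sp] and [Ge, §§1.2, 2]. Let $G$ be the algebraic group $D^*/\mathbb G_m$ over $K$, and let $\ell$ be the number of infinite places at which $D$ splits.

- If $D$ is split, let $\mathcal Z$ be the group of divisors of degree zero on $\mathbb P^1(K)$, and put $i_0=\ell-1$.
- If $D$ is not split, put $\mathcal Z=\mathbb Z$ and $i_0=\ell$.

For an open subgroup $\mathcal K\subset G(\mathbb A_K^\infty)$ and a $\mathcal K$-module $M$, put
$$H^i(\mathcal K,M)=H^i\big(G(K),\operatorname{Hom}(\mathcal Z,\operatorname{Coind}_{\mathcal K}^{G(\mathbb A_K^\infty)}M)(\epsilon)\big).$$
For compact neat $\mathcal K$, this is the $\epsilon$-part of the cohomology of a locally symmetric space. In the split case it has compact supports, and the degree is shifted by one.

We fix a sufficiently small neat level away from $p$. We write $H^i(M)$ when the level is Iwahori at all primes above $p$. We write $\mathbf H^i(M)$ when the Iwahori subgroup at $\mathfrak p$ is replaced by $G(K_{\mathfrak p})$.

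The *$\Pi$-part* of a finite-dimensional Hecke module is the generalized eigenspace on which the unramified Hecke operators have the eigenvalues of $\Pi$. By the Eichler–Shimura–Harder isomorphism and strong multiplicity one, at compact level the $\Pi$-part of rational cohomology is semisimple and $\Pi$-isotypic. It vanishes below degree $i_0$, and at levels that are spherical at $\mathfrak p$.

Let $\mathrm{St}=C(\mathbb P^1(K_{\mathfrak p}),\mathbb Z_p)/\mathbb Z_p$, and let a star denote the continuous $\mathbb Z_p$-dual. The cochain complex of the Bruhat–Tits tree gives two consequences of these vanishing statements:

(a) $\mathbf H^{i_0}(\mathbb Z_p)$ is finitely generated, and its rational $\Pi$-part is zero.

(b) Evaluation at $\mathbf 1_{\mathcal O_{\mathfrak p}}$ embeds the rational $\Pi$-part of $\mathbf H^{i_0}(\mathrm{St}^*)$ in that of $H^{i_0}(\mathbb Z_p)$.

Let $\lambda:K_{\mathfrak p}^*\to\mathbb Z_p$ be a continuous homomorphism. Consider pairs $(\Phi,c)$, where $c\in\mathbb Z_p$ and $\Phi$ is a continuous $\mathbb Z_p$-valued function on $K_{\mathfrak p}^2\smallsetminus0$ with $\Phi(tv)=\Phi(v)+c\lambda(t)$. Modulo constant functions, these pairs form an extension
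$$0\to\mathrm{St}\to\mathcal E(\lambda)\to\mathbb Z_p\to0 .$$
Its dual gives a connecting map $\partial_\lambda:\mathbf H^{i_0}(\mathrm{St}^*)\to\mathbf H^{i_0+1}(\mathbb Z_p)$.

By [Ge, §2.2], $\partial_{\operatorname{ord}}$ is injective on the rational $\Pi$-part. Moreover there is $q_\Pi\in K_{\mathfrak p}^*$, of non-zero valuation and unique up to commensurability, such that on this part
$$\partial_\lambda=\frac{\lambda(q_\Pi)}{\operatorname{ord}_{\mathfrak p}(q_\Pi)}\,\partial_{\operatorname{ord}}\qquad\text{for all }\lambda.\tag{5.1}$$

The same reference shows that $q_\Pi$ is unchanged when $\Pi$ is twisted by a character of finite order that is trivial at $\mathfrak p$, with $\epsilon$ adjusted accordingly. Some quadratic twist of $E$ is split multiplicative over $\mathbb Q_p$, and the twisting character becomes trivial over $K_{\mathfrak p}$. We may therefore assume that $E$ itself has split multiplicative reduction at $p$. Let $\log_q$ be the branch of the logarithm on $\mathbb Q_p^*$ that vanishes at $q_E$.

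### 5.2. The Hida family over $K$

By [Hi1] and [GS], there are analytic functions $a_j(m)$ on a $p$-adic disc about $0$ with the following properties.

- At $m=0$ they are the coefficients of the newform of $E$.
- For positive $m$ divisible by $p-1$, they are the coefficients of the ordinary stabilization of a newform $f_m$. This form has weight $2m+2$, trivial character and fixed level prime to $p$.
- We have $a_p(0)=1$ and
$$a_p'(0)=-\log_p(q_E)/\operatorname{ord}_p(q_E).\tag{5.2}$$

Only finitely many $f_m$ have CM. Otherwise infinitely many would have CM by the same field, and by analyticity so would $E$. Theorem 4.4 therefore gives cuspidal lifts $\Pi_m$ of bounded conductor.

For $m$ close to $0$, these lifts transfer to $D$. Indeed, at a place not above $p$, non-vanishing of the monodromy and absolute irreducibility are both open conditions in the family of Galois representations. We choose the tame level so that all these transfers have fixed vectors.

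Let $\delta$ be a continuous character of $\mathbb Q_p^*$, with values in a compact noetherian local $\mathbb Z_p$-algebra. We view it as a character of $K_p^*=\prod_{\mathfrak q|p}K_{\mathfrak q}^*$ through the norm. For a compact open set $X\subset\mathbb P^1(K_p)$, let $\mathcal C(X,\delta)$ be the module of continuous functions on the cone over $X$ that satisfy $F(tv)=\delta(t)^2F(v)$. The group $G(K_p)$ permutes these modules by
$$(gF)(v)=\delta(\det g)F(g^{-1}v).$$
Let $\mathcal D(X,\delta)$ be the dual module of measures, and put $\mathcal D(\delta)=\mathcal D(\prod_{\mathfrak q}\mathcal O_{\mathfrak q},\delta)$.

The decomposition of $\mathcal O_{\mathfrak q}$ into residue classes defines the operator $U_{\mathfrak q}$ on $H^i(\mathcal D(\delta))$. Multiplying $\delta$ by the unramified character $p\mapsto\beta$ divides $U_{\mathfrak q}$ by $\beta^{f_{\mathfrak q}}$, where $f_{\mathfrak q}$ is the residue degree.

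Let $\langle\cdot\rangle:\mathbb Q_p^*\to1+p\mathbb Z_p$ be the projection with $\langle p\rangle=1$. It defines a character with values in $\Lambda=\mathbb Z_p[[1+p\mathbb Z_p]]$. Let $H^i_\Lambda$ be the ordinary part of the corresponding cohomology. Let $P_m\subset\Lambda$ be the prime attached to $\langle\cdot\rangle^m$. We use Hida's finiteness and control theorems [Hi2] in the following form:

(c) Each $H^i_\Lambda$ is finitely generated, and there are exact sequences
$$0\to H^i_\Lambda/P_m\to H^i(\mathcal D(\langle\cdot\rangle^m))^{\mathrm{ord}}\to H^{i+1}_\Lambda[P_m]\to0 .$$

(d) Let $m\ge0$ be divisible by $p-1$. After inverting $p$, integration against polynomials identifies the middle term with the ordinary cohomology of parallel weight $2m+2$.

The Satake parameters of $\Pi_m$ at $\mathfrak q$ are $(a_p(m)p^{-m-1/2})^{\pm f_{\mathfrak q}}$. So $\Pi_m$ contributes to (d) in degree $i_0$, with $U_{\mathfrak q}$-eigenvalue $a_p(m)^{f_{\mathfrak q}}$.

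Choose an integer $b$ such that $p^b\log_q$ has integral values. Over the ring of dual numbers $\mathbb Z_p[\varepsilon]$, put
$$\delta_\varepsilon=1+\varepsilon p^b\log_q .$$

**Proposition 5.1.** *There is a class $x\in H^{i_0}(\mathcal D(\delta_\varepsilon))$ that is fixed by every $U_{\mathfrak q}$, and whose total mass modulo $\varepsilon$ is a non-zero rational eigenclass $\bar x$ belonging to $\Pi$.*

*Proof.* Let $\mathcal O$ be the Tate algebra of a small disc about $0$, and put $M=H_\Lambda^{i_0}\otimes_\Lambda\mathcal O$. The eigenvalues of the unramified Hecke operators on $\Pi_m$ are polynomials in the functions $a_l(m)\langle l\rangle^{-m}$, for primes $l\ne p$. Together with $U_{\mathfrak q}\mapsto a_p(m)^{f_{\mathfrak q}}$, they define a system of eigenvalues $\vartheta$ with values in $\mathcal O$.

The last term in (c) is finite for all but finitely many $m$. Hence $\vartheta(m)$ occurs in infinitely many fibres of $M$. The largest quotient of $M$ on which the operators act by $\vartheta$ therefore has positive rank. So $\vartheta$ occurs in the generic fibre of $M$.

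Complete $M$ at $m=0$, and let $\widehat M$ be the summand belonging to $\vartheta(0)$. By (c) and (d), the $m$-torsion of $\widehat M$ is a quotient of the $\Pi$-part in degree $i_0-1$, which is zero. Thus $\widehat M$ is free over $\mathbb Q_p[[m]]$.

It follows that $\widehat M$ contains a $\vartheta$-eigenvector that is not divisible by $m$. By (c) and (d), its specialization at $m=0$ is non-zero. Reduce it modulo $m^2$, set $m=p^b\varepsilon$, and multiply by a power of $p$. We obtain an integral class on which $U_{\mathfrak q}$ acts by $a_p(m)^{f_{\mathfrak q}}$.

Finally, multiply the character $\langle\cdot\rangle^m$ by the unramified character $p\mapsto a_p(m)$. All the $U_{\mathfrak q}$-eigenvalues become $1$. By (5.2), the new character is $\delta_\varepsilon$. ∎

### 5.3. The main result

**Theorem 5.2.** *We have $\log_q(N_{K_{\mathfrak p}/\mathbb Q_p}q_\Pi)=0$.*

*Proof.* Put $\lambda=2p^b\log_q\circ N_{K_{\mathfrak p}/\mathbb Q_p}$ and $X'=\prod_{\mathfrak q\ne\mathfrak p}\mathcal O_{\mathfrak q}$. By (5.1), it suffices to find a class with non-zero $\Pi$-part in the kernel of $\partial_\lambda$.

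*Step 1: extension to $\mathbb P^1(K_{\mathfrak p})$.* The balls $X\subset\mathbb P^1(K_{\mathfrak p})$ correspond to the oriented edges of the tree. Put $\widetilde{\mathcal D}=\mathcal D(\mathbb P^1(K_{\mathfrak p})\times X',\delta_\varepsilon)$. We have an exact sequence
$$0\to\widetilde{\mathcal D}\to\prod_X\mathcal D(X\times X',\delta_\varepsilon)\xrightarrow{\,1-U\,}\prod_X\mathcal D(X\times X',\delta_\varepsilon)\to0,$$
where $(U\mu)_X$ is the sum of the $\mu_{X_1}$ over the maximal proper sub-balls $X_1$ of $X$.

The kernel of $1-U$ consists of the compatible families of measures, which gives exactness in the middle. To solve $(1-U)\mu=\mu'$, fix a vertex and set $\mu_X=0$ on the edges leaving it. On the remaining outward edges, put $\mu_{X_1}=(\mu_X-\mu'_X)|_{X_1}$. On the inward edges, the equation itself defines $\mu_X$, by induction on the distance to the vertex.

By Shapiro's lemma, $1-U$ induces $1-U_{\mathfrak p}$ on $H^{i_0}(\mathcal D(\delta_\varepsilon))$. So the class $x$ lifts to a class $\tilde x\in\mathbf H^{i_0}(\widetilde{\mathcal D})$.

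*Step 2: removing the other primes above $p$.* Reduction modulo $\varepsilon$, followed by push-forward to $X'$, gives a map
$$\operatorname{pr}:\mathbf H^{i_0}(\widetilde{\mathcal D})\to\mathbf H^{i_0}(C(X',\mathbb Z_p)^*).$$
We modify $\tilde x$ so that it lies in the kernel of this map.

By (a), there is a polynomial $\mathcal T$ in the unramified Hecke operators that kills $\mathbf H^{i_0}(\mathbb Z_p)$ and has a non-zero eigenvalue on $\Pi$. Then $\operatorname{pr}(\mathcal T\tilde x)$ comes from measures of total mass zero.

Put $U'=\prod_{\mathfrak q\ne\mathfrak p}U_{\mathfrak q}$. On cochains with values of total mass zero, $U'^j$ produces measures that vanish on every residue class modulo $\prod_{\mathfrak q\neq\mathfrak p}\mathfrak q^j$. Hence $\operatorname{pr}(U'^j\mathcal T\tilde x)$ tends to $0$.

All our cochain groups are products of compact groups, so the cohomology groups are compact and Hausdorff. Replace $\tilde x$ by a limit point of the sequence $U'^j\mathcal T\tilde x$. Now $\operatorname{pr}(\tilde x)=0$. Since $U'x=x$, the new class $\tilde x$ lifts $\mathcal Tx$.

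*Step 3: restriction to $\mathcal E(\lambda)$.* Taking the coefficient of $\varepsilon$ identifies $\widetilde{\mathcal D}$ with the $\mathbb Z_p$-dual of $\mathcal C(\mathbb P^1(K_{\mathfrak p})\times X',\delta_\varepsilon)$. In the latter module, the functions of the form
$$c+\varepsilon\big(\Phi(v_{\mathfrak p})+\Phi'(v^{\mathfrak p})\big),\qquad c\in\mathbb Z_p,$$
form a stable submodule $\mathcal N$. Sending such a function to $(\Phi,c)$ gives an exact sequence
$$0\to\varepsilon\,C(X',\mathbb Z_p)\to\mathcal N\to\mathcal E(\lambda)\to0 .$$

The restriction of $\tilde x$ to the first term is $\operatorname{pr}(\tilde x)=0$. So its restriction to $\mathcal N$ comes from $\mathbf H^{i_0}(\mathcal E(\lambda)^*)$. Restricting further gives a class $x_0\in\mathbf H^{i_0}(\mathrm{St}^*)$ with $\partial_\lambda x_0=0$.

The function $\varepsilon\mathbf 1_{\mathcal O_{\mathfrak p}}$ lies in $\mathcal N$. Evaluating there shows that $x_0$ maps to $\mathcal T\bar x\ne0$. So the $\Pi$-part of $x_0$ is non-zero. It is $\Pi$-isotypic by (b), and (5.1) gives $\lambda(q_\Pi)=0$. ∎

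**Corollary 5.3.** *Theorem 0.1 holds.*

*Proof.* We have
$$\log_q\circ N=\log_p\circ N-f_{\mathfrak p}\frac{\log_pq_E}{\operatorname{ord}_pq_E}\operatorname{ord}_{\mathfrak p}=\log_p\circ N-\mathcal L_{\mathfrak p}(E)\operatorname{ord}_{\mathfrak p}.$$
So Theorem 5.2 gives the first assertion. It also shows that $Nq_\Pi$ and $q_E$ are commensurable. This settles the case $K_{\mathfrak p}=\mathbb Q_p$.

Suppose that $K/\mathbb Q$ is Galois, that $D$ is split and that $\epsilon=1$. By strong multiplicity one, the decomposition group at $\mathfrak p$ preserves $\Pi$. By transport of structure, it preserves $q_\Pi$ up to commensurability. Comparing valuations, it preserves $q_\Pi$ up to roots of unity. Hence $q_\Pi$ is commensurable with its norm, and so with $q_E$. ∎

### 5.4. Exceptional zeros

Suppose that $E/K$ has multiplicative reduction at every prime above $p$. Then $\Pi$ is ordinary at $p$. Let $L_p(E/K,s)$ be Deppe's cyclotomic $p$-adic $L$-function of $\Pi$. By Theorem 4.4, it interpolates the values $L(E/K,\chi,1)/\Omega_\Pi$, with the usual Gauss sums and factors at $p$.

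**Theorem 5.4.** *The function $L_p(E/K,s)$ satisfies the conclusions of Theorem 0.2.*

*Proof.* By [De], it vanishes to order at least $e$ at $s=0$. By [Be, Theorem 4.17], recalled in [Ge, §3.2],
$$\frac1{e!}L_p^{(e)}(E/K,0)=2^{e'}\prod_{\mathfrak p\ \mathrm{split}}\frac{\log_pN_{K_{\mathfrak p}/\mathbb Q_p}(q_\Pi)}{\operatorname{ord}_{\mathfrak p}(q_\Pi)}\cdot\frac{L(\frac12,\Pi)}{\Omega_\Pi}.$$
Here $q_\Pi$ is taken at the prime $\mathfrak p$, and the factor $2$ is the modified Euler factor at a non-split prime. Corollary 5.3 identifies each quotient in the product with $\mathcal L_{\mathfrak p}(E)$.

Finally, $q_E$ is transcendental by [BDGP]. So $\log_pq_E\ne0$, and every $\mathcal L_{\mathfrak p}(E)$ is non-zero. This gives the last assertion of Theorem 0.2. ∎
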